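\documentclass[3p,11pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfzero}{\boldsymbol{0}}
\newcommand{\bfdelta}{\boldsymbol{\delta}}
\newcommand{\bfPi}{\boldsymbol{\Pi}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
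\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\set}[1]{\{{#1}\}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\begin{document}
\begin{frontmatter}
\title{Association Schemes with Noncyclotomic Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An association scheme is a highly regular coloring of the pairs of a finite set.
When its adjacency matrices commute, their eigenvalues generate a number field, called its splitting field.
In 1980, Norton asked whether this field always lies in a cyclotomic field, as it does for schemes that arise from groups.
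In this paper, we show that it does not.
In fact, the splitting fields of commutative association schemes are exactly the Galois number fields that are totally real or CM.
In particular, there is a symmetric scheme with six classes whose eigenvalues have Galois group $S_3$.
More generally, every finite-dimensional rational algebra with a positive involution is a direct summand of the adjacency algebra of some scheme.
The proof adapts the method by which Steiner equiangular tight frames are built from permutation matrices and Hadamard matrices.
\end{abstract}
\end{frontmatter}

\section{Introduction}

An association scheme is a combinatorial generalization of a finite group.
Specifically, an \textit{association scheme} with $d$ \textit{classes} is a sequence of nonzero $\set{0,1}$-valued square matrices $\bfA_0,\dotsc,\bfA_d$ such that $\bfA_0$ is the identity matrix, $\sum_i\bfA_i$ is the all-ones matrix, each $\bfA_i^\rmT$ is again in the sequence, and the \textit{adjacency algebra}
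\begin{equation*}
\calB=\Span_\bbQ\set{\bfA_0,\dotsc,\bfA_d}
\end{equation*}
is closed under multiplication.
The scheme is \textit{commutative} if $\calB$ is, and is \textit{symmetric} if every $\bfA_i$ is.
Symmetric schemes are commutative.
For example, the edges and non-edges of a pentagon give a symmetric scheme with two classes.
Its irrational eigenvalues $\frac12(-1\pm\sqrt5)$ are sums of fifth roots of unity.

\begin{definition}
The \textit{splitting field} of a commutative association scheme is the subfield of $\bbC$ generated by the eigenvalues of $\bfA_0,\dotsc,\bfA_d$.
\end{definition}

These eigenvalues play the role of the character table of a group, whose entries are always sums of roots of unity.
This suggests the following question, which was posed by Norton in 1980 and is recorded in the book of Bannai and Ito~\cite{BannaiI84}; see also~\cite{HermanM23}.

\begin{question}
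\label{question.Norton}
Is the splitting field of every commutative association scheme contained in a cyclotomic field?
\end{question}

Several partial results point toward a positive answer.
It is positive for schemes formed by the orbits of a transitive permutation group on pairs~\cite{BannaiI84}.
Munemasa~\cite{Munemasa91} showed it is positive whenever the Krein parameters of the scheme are rational.
It is also positive for schemes with at most three classes, and for nonsymmetric schemes with four~\cite{HermanM23}.
The analogous statement for fusion categories is a theorem of Etingof, Nikshych and Ostrik~\cite{EtingofNO05}.
On the other hand, Herman and Maleki~\cite{HermanM23} found feasible parameter sets with noncyclotomic eigenvalues, without constructing schemes that have them.
To our knowledge, no such scheme has been constructed before.

In this paper, we answer Question~\ref{question.Norton} in the negative, and determine exactly which fields are splitting fields (Corollary~\ref{corollary.fields}).
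This follows from a more general fact.
If $\calA$ is any rational algebra of dimension $n\geq2$ with a positive involution,
then there is a scheme with $2n$ classes whose adjacency algebra is $\bbQ^{n+1}\oplus\calA$ (Theorem~\ref{theorem.scheme}).
The closest result of this kind that we know is Estes's theorem that every totally real algebraic integer is an eigenvalue of a graph~\cite{Estes92}.
The added difficulty for schemes is that the algebra needs an entire basis of matrices with disjoint supports.

Our method comes from the theory of \textit{equiangular tight frames} (ETFs).
Fickus, Jasper, Mixon and Peterson~\cite{FickusJMP21} lift the incidence matrix of a block design to a permutation matrix, and combine it with Hadamard matrices.
This gives them explicit Naimark complements of the \textit{Steiner ETFs} of~\cite{GoethalsS70,FickusMT12}, which are flat after a further change of basis when the design is resolvable.
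Their product of a permutation matrix with a block-diagonal array of Hadamard matrices is a multiple of an orthogonal matrix.
We use such products as changes of basis.
They preserve all algebraic relations among a family of matrices, while the design dictates which of their entries are added together.
Related devices include Craigen's weaving~\cite{Craigen95} and the mutually unbiased bases of Wocjan and Beth~\cite{WocjanB05}.

Section~2 gathers the known facts that we use, including the standard necessary conditions on splitting fields.
In Section~3, we represent $\calA$ by $\set{0,\pm1}$-valued matrices with disjoint supports.
The main point there is that the parallelogram law can be applied to the entries of a representation.
In Section~4, we turn these matrices into an association scheme and settle Question~\ref{question.Norton}.
Section~5 gives two further consequences.

The schemes we construct are very large and are imprimitive.
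We do not settle Question~\ref{question.Norton} within the class of primitive schemes.

\section{Preliminaries}

Let $[g]=\set{1,\dotsc,g}$, let $\bfI$ and $\bfJ$ denote identity and all-ones matrices, and let $\bfdelta_i$ denote the $i$th standard basis vector.
We call a matrix \textit{ternary} if it is $\set{0,\pm1}$-valued, \textit{flat} if it is $\set{\pm1}$-valued, and \textit{hollow} if its diagonal is zero.

A \textit{weighing matrix} of weight $k$ is a square ternary matrix $\bfW$ with $\bfW\bfW^\rmT=k\bfI$.
These exist for every $k\geq1$, since if $\bfW$ has weight $k$ then
\begin{equation*}
\left[\begin{array}{rl}\bfW&\bfI\\-\bfI&\bfW^\rmT\end{array}\right]
\end{equation*}
has weight $k+1$.
A \textit{Hadamard matrix} is a flat weighing matrix.
Paley~\cite{Paley33} constructed one of size $h$ whenever $4$ divides $h$ and $h-1$ is prime.
By Dirichlet's theorem, every positive integer thus divides the size of some Hadamard matrix.

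We also need the following result of Wilson~\cite{Wilson72}.
Let $q\equiv1\bmod\ell$ be a prime power that is sufficiently large in terms of $\ell$ and $g$,
and let $\calC$ be the subgroup of index $\ell$ in $\bbF_q^\times$.
Assign a coset of $\calC$ to each pair $x<y$ in $[g]$.
Then there exist $a_1,\dotsc,a_g\in\bbF_q$ such that every $a_y-a_x$ with $x<y$ lies in its assigned coset.

Now let $\calA$ be an associative unital $\bbQ$-algebra of finite dimension $n$.
For $a\in\calA$, let $\tau(a)$ be $\frac1n$ times the trace of left multiplication by $a$.
A \textit{positive involution} on $\calA$ is a linear map $a\mapsto a^*$ such that
\begin{equation*}
(a^*)^*=a,
\qquad
(ab)^*=b^*a^*,
\qquad
\tau(a^*a)>0\ \text{ whenever } a\neq0.
\end{equation*}
Such an algebra is semisimple, since $a^*a$ is nilpotent for any $a$ in its radical.
Left and right multiplication by $a$ therefore have the same trace, which gives $\tau(a^*)=\tau(a)$.
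It follows that $\langle a,b\rangle=\tau(a^*b)$ is a symmetric positive-definite form on $\calA$.
Under this form the involution is an isometry, and left multiplication by $a^*$ is the adjoint of left multiplication by $a$.

For example, recall that a number field is \textit{totally real} if all of its embeddings in $\bbC$ are real,
and is \textit{CM} if it is a totally imaginary quadratic extension of a totally real field.
A number field in $\bbC$ is of one of these two types precisely when complex conjugation preserves it and commutes with each of its embeddings $\sigma$.
In this case, conjugation is a positive involution, since $n\tau(\overline{a}a)=\sum_\sigma|\sigma(a)|^2$.
These notions give the following well-known necessary conditions.

\begin{proposition}
\label{proposition.necessary}
Transposition is a positive involution on the adjacency algebra $\calB$ of any association scheme, and on each simple component of $\calB$.
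If the scheme is commutative, its splitting field $\bbL$ is Galois over $\bbQ$, and is totally real or CM.
If the scheme is symmetric, $\bbL$ is totally real.
\end{proposition}

\begin{proof}
Under the Frobenius inner product on $\calB$, left multiplication by $\bfA^\rmT$ is the adjoint of left multiplication by $\bfA$.
This gives positivity.
Any primitive central idempotent $\bfE$ has $\bfE^\rmT\bfE\neq\bfzero$, and so $\bfE^\rmT=\bfE$.
Transposition thus restricts to each simple component.

If $\calB$ is commutative, its members are simultaneously unitarily diagonalizable.
Their eigenvalues are the values of the homomorphisms $\varphi:\calB\to\bbC$, each of which satisfies $\varphi(\bfA^\rmT)=\overline{\varphi(\bfA)}$.
For any embedding $\sigma$ of $\bbL$, the map $\sigma\circ\varphi$ is another such homomorphism.
Thus $\sigma(\bbL)=\bbL$, and $\sigma$ commutes with conjugation.
In the symmetric case, all of the eigenvalues are real.
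\end{proof}

\section{Ternary models of algebras with positive involution}

To motivate this section, let $\bfS$ be a symmetric hollow weighing matrix of size $6$ and weight $5$.
Then $\bfI$ and $\bfS$ span a copy of $\bbQ(\sqrt5)$.
Replacing the entries $0$, $1$ and $-1$ of $\bfS$ with the $2\times2$ matrices $\bfzero$, $\bfI$ and $\bfJ-\bfI$ gives the adjacency matrix of the icosahedron, whose distance scheme has splitting field $\bbQ(\sqrt5)$.
To treat larger algebras in this way, we need several ternary matrices with disjoint supports.

For the rest of this section, fix a $\bbQ$-algebra $\calA$ of dimension $n\geq2$ with a positive involution, and let $m=n-1$.
The involution is an isometry that preserves $\ker\tau$.
We may thus fix an orthogonal basis $s_1,\dotsc,s_m$ for $\ker\tau$ with $s_i^*=\varepsilon_is_i$, where $\varepsilon_i\in\set{\pm1}$.

\begin{definition}
A sequence $\bfS=(\bfS_1,\dotsc,\bfS_m)$ of rational $g\times g$ matrices is a \textit{representation} with \textit{scale} $\alpha$, where $\alpha>0$ is rational,
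if the linear map $\rho$ on $\calA$ defined by $\rho(1)=\bfI$ and $\rho(\alpha s_i)=\bfS_i$ satisfies
\begin{equation*}
\rho(ab)=\rho(a)\rho(b),
\qquad
\rho(a^*)=\rho(a)^\rmT,
\qquad
\forall a,b\in\calA.
\end{equation*}
A representation is a \textit{model} if every $\bfS_i$ is hollow.
\end{definition}

Positive rational multiples of representations are representations, as are direct sums of representations with the same scale.
Moreover, if $\bfU$ is a square rational matrix with $\bfU\bfU^\rmT=\kappa\bfI$ and $\kappa>0$, then the matrices $\bfU\bfS_i\bfU^\rmT$ form a representation with scale $\kappa\alpha$.

In a model, $\Tr\rho(a)=g\tau(a)$ holds for $a=1,s_1,\dotsc,s_m$, and so holds for all $a$.
Therefore
\begin{equation}
\label{equation.orthogonality}
\Tr(\bfS_i^\rmT\bfS_j^{})=g\alpha^2\langle s_i,s_j\rangle.
\end{equation}
In particular, $\bfI,\bfS_1,\dotsc,\bfS_m$ are nonzero and mutually orthogonal, and $\rho$ is injective.
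We first check that models exist.
The use of the trace form to obtain rational symmetric matrices is classical; compare~\cite{Krakowski58}.

\begin{proposition}
\label{proposition.existence}
The algebra $\calA$ has a model.
\end{proposition}

\begin{proof}
Let $s$ be any of $1,s_1,\dotsc,s_m$.
By Lagrange's theorem, $\langle s,s\rangle^{-1}$ is the sum of four rational squares.
The matrix of multiplication by the corresponding quaternion has four orthogonal columns in $\bbQ^4$, each of squared norm $\langle s,s\rangle^{-1}$.
Tensoring $s$ with these columns, for every such $s$, gives an orthonormal basis for $\calA\otimes\bbQ^4$.
In this basis, left multiplication gives a representation $\bfS$ of size $g=4n$ with $\Tr\bfS_i=0$ for all $i$.

Let $\bfT$ be the cyclic shift of size $g$, and let $\bfh_1,\dotsc,\bfh_h$ be the columns of a Hadamard matrix whose size $h$ is divisible by $g$.
The matrices $\frac1h\bfh_z^{}\bfh_z^\rmT$ are mutually orthogonal projections that sum to $\bfI$.
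Thus the matrices
\begin{equation*}
\sum_{z=1}^h\bfT^z\bfS_i\bfT^{-z}\otimes\tfrac1h\bfh_z^{}\bfh_z^\rmT,
\qquad i\in[m],
\end{equation*}
form a representation.
Each of their diagonal entries is $\frac1g\Tr\bfS_i=0$.
\end{proof}

We regard a model as a single matrix whose entries are the vectors
\begin{equation*}
\bfS(x,y)=(\bfS_1(x,y),\dotsc,\bfS_m(x,y))\in\bbQ^m.
\end{equation*}
Writing $\bfu^*=(\varepsilon_1u_1,\dotsc,\varepsilon_mu_m)$, we have $\bfS(y,x)=\bfS(x,y)^*$.
Our goal is a model in which every nonzero entry is some $\pm\bfdelta_i$.
To reach it, we track only how often each entry occurs.

\begin{definition}
Let $\calP$ be the rational vector space generated by symbols $[\bfu]$ for $\bfu\in\bbQ^m$, subject to the relations $[\bfzero]=0$ and $[\bfu]=[-\bfu]=[\bfu^*]$.
Let $\calP_+$ be the set of nonnegative rational combinations of these symbols.
The \textit{profile} of a model $\bfS$ is $\sum_{x<y}[\bfS(x,y)]$.
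A member of $\calP_+$ is \textit{attainable} if it is a positive multiple of the profile of a model.
\end{definition}

Note that $\calP$ has a basis indexed by the sets $\set{\pm\bfu,\pm\bfu^*}$ with $\bfu\neq\bfzero$.
We now give two ways to alter a profile.
The first rests on the identity
\begin{equation*}
\left[\begin{array}{rr}1&1\\1&-1\end{array}\right]
\left[\begin{array}{cc}\bfu&\bfzero\\\bfzero&\bfv\end{array}\right]
\left[\begin{array}{rr}1&1\\1&-1\end{array}\right]
=\left[\begin{array}{cc}\bfu+\bfv&\bfu-\bfv\\\bfu-\bfv&\bfu+\bfv\end{array}\right].
\end{equation*}
We want to apply this to many chosen pairs of entries at once, without adding any other entries together.
As with Steiner ETFs, we first use a permutation to decide which entries meet, and then apply Hadamard matrices.

\begin{proposition}
\label{proposition.merge}
Let $\pi\in\calP_+$, let $t>0$ be rational, and let $\bfu,\bfv\in\bbQ^m$ be nonzero.
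If $\pi+t([\bfu]+[\bfv])$ is attainable, then so is $\pi+\frac t2([\bfu+\bfv]+[\bfu-\bfv])$.
\end{proposition}

\begin{proof}
Let $\bfS$ be a model of size $g$ that attains $\pi+t([\bfu]+[\bfv])$.
Let $\bfH$ be a Hadamard matrix with columns $\bfh_1,\dotsc,\bfh_h$, where $h$ is divisible by $2^gg!$.
Let $\bfS^{(1)},\dotsc,\bfS^{(h)}$ be the conjugates of $\bfS$ by the $g\times g$ signed permutation matrices, with each such matrix used equally often.
These are models with a common scale.

Fix a two-element subset $e=\set{x,y}$ of $[g]$, where $x<y$.
As a multiset, the list $\bfS^{(1)}(x,y),\dotsc,\bfS^{(h)}(x,y)$ does not depend on $e$.
It is invariant under $\bfw\mapsto-\bfw$ and $\bfw\mapsto\bfw^*$, and
\begin{equation*}
\sum_{z=1}^h[\bfS^{(z)}(x,y)]=\beta\bigl(\pi+t[\bfu]+t[\bfv]\bigr),
\end{equation*}
where $\beta$ is a fixed positive rational multiple of $h$.
We choose $h$ so that $\frac14\beta t$ is an integer.
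An invariant multiset gives the same multiplicity to all members of any set $\set{\pm\bfw,\pm\bfw^*}$.
Comparing coefficients, our list thus contains the invariant multiset made of $\frac14\beta t$ copies of the eight vectors $\pm\bfu,\pm\bfu^*,\pm\bfv,\pm\bfv^*$.
We can therefore select $\beta t$ disjoint pairs of indices in $[h]$, each of which carries one of the pairs of entries $\pm(\bfu,\bfv)$ or $\pm(\bfu^*,\bfv^*)$.
Let $b_e:[h]\to\bbZ_h$ be a function whose nonempty level sets are these pairs and the remaining singletons.

Let $\bfT$ be the cyclic shift of size $h$.
For each $x\in[g]$, define
\begin{equation*}
\bfU_x=\sum_{z=1}^h\bfh_z^{}\bfdelta_z^\rmT\otimes\bigotimes_e\bfU_{x,e,z},
\qquad
\bfU_{x,e,z}=\left\{\begin{array}{ll}
\bfT^{b_e(z)},&x=\min e,\\
\bfI_h,&x=\max e,\\
\bfH,&x\notin e,
\end{array}\right.
\end{equation*}
where $e$ runs over the two-element subsets of $[g]$ in a fixed order.
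Then $\bfU_x^{}\bfU_x^\rmT=h^{1+\binom{g-1}2}\bfI$ for every $x$.
Letting $\bfU=\bigoplus_x\bfU_x$, the matrices
\begin{equation*}
\widetilde{\bfS}_i
=h^{-\binom{g-2}2}\,\bfU\Bigl(\sum_{z=1}^h\bfS_i^{(z)}\otimes\bfdelta_z^{}\bfdelta_z^\rmT\otimes\bfI\Bigr)\bfU^\rmT
\end{equation*}
thus form a representation.
As a $g\times g$ array, $\widetilde{\bfS}_i$ has $(x,y)$th submatrix
\begin{equation*}
\sum_{z=1}^h\bfS_i^{(z)}(x,y)\,\bfM_{x,y,z},
\qquad
\bfM_{x,y,z}=h^{-\binom{g-2}2}\,\bfh_z^{}\bfh_z^\rmT\otimes\bigotimes_e\bfU_{x,e,z}^{}\bfU_{y,e,z}^\rmT.
\end{equation*}
This vanishes when $x=y$, and so $\widetilde{\bfS}$ is a model.

Now let $x<y$.
The factor $\bfU_{x,e,z}^{}\bfU_{y,e,z}^\rmT$ equals $\bfT^{b_e(z)}$ if $e=\set{x,y}$.
It is flat if $e$ contains exactly one of $x$ and $y$, and it equals $h\bfI$ for the remaining $\binom{g-2}2$ choices of $e$.
Thus $\bfM_{x,y,z}$ is ternary, and the number $N$ of its nonzero entries does not depend on $x$, $y$ or $z$.
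For $z\neq z'$, the supports of $\bfM_{x,y,z}$ and $\bfM_{x,y,z'}$ are equal if $\set{z,z'}$ is one of the pairs selected for $\set{x,y}$, and are disjoint otherwise.
These two matrices are also orthogonal in the Frobenius inner product, since $\bfh_z^\rmT\bfh_{z'}^{}=0$.
When their supports are equal, their signs therefore agree in exactly $\frac N2$ positions.

It follows that each singleton $\set{z}$ contributes $N[\bfS^{(z)}(x,y)]$ to the profile of $\widetilde{\bfS}$,
while each selected pair contributes $\frac N2([\bfu+\bfv]+[\bfu-\bfv])$.
This profile is thus $\binom g2N\beta$ times $\pi+\frac t2([\bfu+\bfv]+[\bfu-\bfv])$.
\end{proof}

The second operation shrinks some entries relative to the others.

\begin{proposition}
\label{proposition.divide}
Let $\pi\in\calP_+$, let $t>0$ be rational, let $\bfu\in\bbQ^m$ be nonzero, and let $k$ be a positive integer.
If $\pi+t[\bfu]$ is attainable, then so is $\pi+k^2t[\frac1k\bfu]$.
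\end{proposition}

\begin{proof}
By taking direct sums, we obtain a model $\bfS$ of some size $g$ whose profile is $\beta(\pi+t[\bfu])$, where $\beta t$ is an integer.
Mark $\beta t$ of the pairs $\set{x,y}$ for which $[\bfS(x,y)]=[\bfu]$.
Let $\bfW$ be a weighing matrix of weight $k$, and define
\begin{equation*}
\bfU_x=\bigotimes_e\bfU_{x,e},
\qquad
\bfU_{x,e}=\left\{\begin{array}{ll}
\bfI\otimes\bfI,&x\notin e,\\
\bfI\otimes\bfW,&e\text{ is marked and }x=\max e,\\
\bfW\otimes\bfI,&\text{otherwise},
\end{array}\right.
\end{equation*}
where each $\bfI$ has the size of $\bfW$.
Then $\bfU_x^{}\bfU_x^\rmT=k^{g-1}\bfI$ for every $x$.
Letting $\bfU=\bigoplus_x\bfU_x$, the matrices $\widetilde{\bfS}_i=\frac1k\bfU(\bfS_i\otimes\bfI)\bfU^\rmT$ form a representation.
Their $(x,y)$th submatrices are $\frac1k\bfS_i(x,y)\bfU_x^{}\bfU_y^\rmT$, and so they form a model.

Let $x<y$.
For $e\neq\set{x,y}$, the factor $\bfU_{x,e}^{}\bfU_{y,e}^\rmT$ is ternary.
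For $e=\set{x,y}$, it equals $\bfW\otimes\bfW^\rmT$ if $e$ is marked, and equals $k\bfI$ if not.
The nonzero entries of $\frac1k\bfU_x^{}\bfU_y^\rmT$ are thus $\pm\frac1k$ in the marked case, and $\pm1$ in the unmarked case.
Its squared Frobenius norm $N$ does not depend on $x$ and $y$, and so it has $k^2N$ and $N$ nonzero entries in these two cases, respectively.
The profile of $\widetilde{\bfS}$ is therefore $N\beta(\pi+k^2t[\frac1k\bfu])$.
\end{proof}

Both operations preserve the sum, over the profile, of any quadratic form that is invariant under $\bfu\mapsto\bfu^*$.
The proof of the next result shows that there is no other obstruction.

\begin{theorem}
\label{theorem.ternary}
The algebra $\calA$ has a model in which $\bfS_1,\dotsc,\bfS_m$ are ternary and have pairwise disjoint supports.
\end{theorem}

\begin{proof}
For $\mu,\nu\in\calP_+$, write $\mu\sim\nu$ if, for all $\pi\in\calP_+$ and all rational $t>0$, $\pi+t\mu$ is attainable exactly when $\pi+t\nu$ is.
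This is an equivalence relation that respects sums and positive rational multiples.
We first claim that for all $\bfu,\bfv\in\bbQ^m$ and $r\in\bbQ$,
\begin{align}
\label{equation.scaling}
[r\bfu]&\sim r^2[\bfu],\\
\label{equation.parallelogram}
[\bfu+\bfv]+[\bfu-\bfv]&\sim2[\bfu]+2[\bfv].
\end{align}

For~\eqref{equation.scaling}, let $k$ be a positive integer.
If $\pi+t[k\bfu]$ is attainable, then so is $\pi+k^2t[\bfu]$ by Proposition~\ref{proposition.divide}.
Conversely, assume $\pi+k^2t[\bfu]$ is attainable, and write $\pi=\sum_jt_j[\bfw_j]$.
Applying Proposition~\ref{proposition.divide} to each of these summands in turn shows that $k^2(\sum_jt_j[\frac1k\bfw_j]+t[\bfu])$ is attainable.
Multiplying the corresponding model by $k$ then shows that $\pi+t[k\bfu]$ is.
Thus $[k\bfu]\sim k^2[\bfu]$.
For $r=\pm\frac kl$ with $l$ a positive integer, this gives $l^2[r\bfu]\sim[k\bfu]\sim k^2[\bfu]$, as needed.
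The case $r=0$ is trivial.

If any of $\bfu$, $\bfv$ and $\bfu\pm\bfv$ is zero, then~\eqref{equation.parallelogram} follows from~\eqref{equation.scaling}.
Otherwise, Proposition~\ref{proposition.merge} lets us replace $2[\bfu]+2[\bfv]$ with $[\bfu+\bfv]+[\bfu-\bfv]$.
It also lets us replace the latter with $\frac12([2\bfu]+[2\bfv])$, which is equivalent to $2[\bfu]+2[\bfv]$ by~\eqref{equation.scaling}.
This proves the claim.

Now let $\bfS$ be the model given by Proposition~\ref{proposition.existence}, let $\mu$ be its profile, and let
\begin{equation*}
\nu=\tfrac12\sum_{i=1}^m\Tr(\bfS_i^\rmT\bfS_i^{})[\bfdelta_i].
\end{equation*}
It suffices to show that $\mu\sim\nu$, since every nonzero entry of a model that attains $\nu$ is some $\pm\bfdelta_i$.

We begin by showing that $\mu-\nu$ lies in the span of the differences of the two sides of~\eqref{equation.parallelogram}.
Let $F:\calP\to\bbQ$ be any linear functional that vanishes on these differences.
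Then $f(\bfu)=F([\bfu])$ satisfies the parallelogram law, and so is a quadratic form by the argument of Jordan and von Neumann~\cite{JordanN35}.
Indeed, $B(\bfu,\bfv)=\frac14[f(\bfu+\bfv)-f(\bfu-\bfv)]$ is symmetric, with $B(\bfzero,\bfv)=0$ and $B(\bfu+\bfw,\bfv)+B(\bfu-\bfw,\bfv)=2B(\bfu,\bfv)$.
Hence $B$ is biadditive and so $\bbQ$-bilinear, and $f(\bfu)=B(\bfu,\bfu)$.
Since $f(\bfu^*)=f(\bfu)$, \eqref{equation.orthogonality} gives
\begin{equation*}
F(\mu)
=\tfrac12\sum_{x,y}f(\bfS(x,y))
=\tfrac12\sum_{i,j=1}^mB(\bfdelta_i,\bfdelta_j)\Tr(\bfS_i^\rmT\bfS_j^{})
=F(\nu).
\end{equation*}
As $F$ is arbitrary, $\mu-\nu$ lies in that span.
We can thus write $\mu-\nu=\sum_jc_j(\pi_j'-\pi_j)$, where each $c_j>0$ and where $\pi_j\sim\pi_j'$ are the two sides of an instance of~\eqref{equation.parallelogram} in some order.
Letting $\pi=\sum_jc_j\pi_j$, we obtain
\begin{equation}
\label{equation.stable}
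\mu+\pi=\nu+\sum_jc_j\pi_j'\sim\nu+\pi.
\end{equation}

What is left is to cancel $\pi$.
Consider the set of all $\bfu\in\bbQ^m$ for which $t\mu\sim[\bfu]+\pi'$ for some $t>0$ and some $\pi'\in\calP_+$.
By~\eqref{equation.scaling} and~\eqref{equation.parallelogram}, this set is a subspace.
It contains all entries of $\bfS$, and these span $\bbQ^m$ because $\bfS_1,\dotsc,\bfS_m$ are linearly independent.
It is therefore all of $\bbQ^m$.
Summing over the terms of $\pi$ gives $t\mu\sim\pi+\pi'$ for some $t>0$ and $\pi'\in\calP_+$.
Adding $\pi'$ to~\eqref{equation.stable} then yields $\mu+t\mu\sim\nu+t\mu$.
Since $\bfdelta_1,\dotsc,\bfdelta_m$ span $\bbQ^m$, the same reasoning yields $\mu+t'\nu\sim\nu+t'\nu$ for some $t'>0$.

Take an integer $T\geq\max\set{t,t'}$.
For each $j=0,\dotsc,2T$, at least one of $j$ and $2T-j$ is at least $T$, and so
\begin{equation*}
\mu+\bigl(j\mu+(2T-j)\nu\bigr)\sim\nu+\bigl(j\mu+(2T-j)\nu\bigr).
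\end{equation*}
Chaining these equivalences gives $(2T+1)\mu\sim(2T+1)\nu$, and so $\mu\sim\nu$.
\end{proof}

\section{Association schemes from ternary models}

In the example of the icosahedron, the support of $\bfS$ was a complete graph, which is itself a class of an association scheme.
Theorem~\ref{theorem.ternary} gives no such control over the supports.
To gain it, we place a copy of the model on each block of a suitable design, and flatten the result as in~\cite{FickusJMP21}.
The new supports are built from parallel classes of an affine plane, and so have rational eigenvalues.
The resulting signed matrices form a \textit{regular weight} in the sense of Higman~\cite{Higman76}, and the final passage to a double cover is standard.

\begin{theorem}
\label{theorem.scheme}
Let $\calA$ be a $\bbQ$-algebra of finite dimension $n\geq2$ with a positive involution.
Then there exists an association scheme with $2n$ classes whose adjacency algebra is isomorphic to $\bbQ^{n+1}\oplus\calA$.
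Under this isomorphism, transposition acts as the identity on $\bbQ^{n+1}$ and as the given involution on $\calA$.

In particular, this scheme is commutative if $\calA$ is, and is symmetric if the involution is the identity.
\end{theorem}

\begin{proof}
Let $m=n-1$, and let $\bfS$ be a model of size $g$ as given by Theorem~\ref{theorem.ternary}.
Call $\set{x,y}$ an \textit{edge} of \textit{color} $i$ if $\bfS_i(x,y)\neq0$.
Since $\bfS_i^\rmT=\pm\bfS_i^{}$ and the supports are disjoint, each edge has a well-defined color.
By~\eqref{equation.orthogonality}, every color occurs.
Let $\ell$ be the number of edges.

Take a large prime $p\equiv-1\bmod4\ell g!$, let $q=p^2$, and let $\calC$ be the subgroup of index $\ell$ in $\bbF_q^\times$.
Since $\ell$ divides $p+1$, $\calC$ contains $\bbF_p^\times$, and in particular contains $-1$.
Fix a bijection between the edges and the cosets of $\calC$, and assign arbitrary cosets to the non-edges.
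Wilson's result gives distinct $a_1,\dotsc,a_g\in\bbF_q$ such that, for each edge $\set{x,y}$, the differences $\pm(a_x-a_y)$ lie in its coset.
Let $\calD_i$ be the union of the cosets of the edges of color $i$.
Let $\bfB_i$ be the symmetric $\set{0,1}$-valued $q\times q$ matrix with $\bfB_i(t,t')=1$ precisely when $t-t'\in\calD_i$.

Let $\Lambda$ contain one member of each pair $\set{\lambda,-\lambda}$ in $\calC$.
The integer
\begin{equation*}
f=g|\Lambda|=g\cdot\tfrac{p-1}2\cdot\tfrac{p+1}\ell
\end{equation*}
is divisible by $4g!$.
By Dirichlet's theorem, there is a prime congruent to $f-1$ modulo $f^2$.
Write it as $h-1$.
Then $h=kf$ where $k\equiv1\bmod f$.
Thus $k$ is coprime to $g!$, and Paley's construction gives a Hadamard matrix $\bfH$ of size $h$.

We now define a design on the $v=qk$ vertices of $\bbF_q\times\bbZ_k$.
It has one block for each $(\lambda,t,c,c')\in\Lambda\times\bbF_q\times\bbZ_k\times\bbZ_k$, namely the injection
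\begin{equation}
\label{equation.blocks}
[g]\to\bbF_q\times\bbZ_k,
\qquad
x\mapsto(\lambda a_x+t,\ cx+c').
\end{equation}
Let $b$ be the number of blocks.
Given a vertex and any $x$, $\lambda$ and $c$, exactly one choice of $t$ and $c'$ maps $x$ to that vertex.
Each vertex therefore lies in exactly $g|\Lambda|k=h$ blocks.

The $bg=vh$ incidences of this design can be listed block by block, or vertex by vertex.
As in~\cite{FickusJMP21}, let $\bfPi$ be a permutation matrix that takes the first ordering to the second.
Define
\begin{equation*}
\bfU=(\bfI_v\otimes\bfH)\bfPi,
\qquad
\widetilde{\bfS}_i=\bfU(\bfI_b\otimes\bfS_i)\bfU^\rmT.
\end{equation*}
Since $\bfU\bfU^\rmT=h\bfI$, the matrices $\widetilde{\bfS}_i$ form a representation, and the corresponding map $\rho$ is still injective.
Thus
\begin{equation*}
\calB_-=\Span_\bbQ\set{\bfI,\widetilde{\bfS}_1,\dotsc,\widetilde{\bfS}_m}
\end{equation*}
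is an algebra isomorphic to $\calA$, with transposition corresponding to the involution.

We claim that $\widetilde{\bfS}_i$ is ternary, and that its entrywise absolute value is $\bfB_i\otimes\bfJ_{kh}$.
Regard $\widetilde{\bfS}_i$ as a $v\times v$ array of $h\times h$ submatrices, and consider the submatrix indexed by the vertices $(t_1,c_1)$ and $(t_2,c_2)$.
It has one summand for each choice of a block and an ordered edge $(x,y)$ that this block maps to these two vertices.
That summand is $\bfS_i(x,y)$ times an outer product of two columns of $\bfH$, and such an outer product is flat.
By~\eqref{equation.blocks}, any such choice satisfies
\begin{equation*}
t_1-t_2=\lambda(a_x-a_y),
\qquad
c_1-c_2=c(x-y).
\end{equation*}
If $t_1=t_2$, there is no such choice.
If $t_1\neq t_2$, there is exactly one.
Indeed, the coset of $t_1-t_2$ determines the edge $\set{x,y}$, and the first equation then determines its ordering and $\lambda\in\Lambda$.
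The second equation determines $c$, since $x-y$ is a unit in $\bbZ_k$.
Finally, $(t_1,c_1)$ determines $t$ and $c'$.
This edge has color $i$ precisely when $t_1-t_2\in\calD_i$, which proves the claim.

We next compute the algebra generated by these supports.
Each $\calD_i\cup\set{0}$ is a union of some number $d_i>0$ of the $p+1$ one-dimensional $\bbF_p$-subspaces of $\bbF_q$.
For each such subspace $L$, let $\bfP_L$ be the orthogonal projection onto the functions on $\bbF_q$ that sum to zero and are constant on the cosets of $L$.
Cosets of distinct subspaces meet in exactly one point, and so these projections are mutually orthogonal.
Each has rank $p-1$, and so they sum to $\bfI-\frac1q\bfJ$.
Let $\bfE_0=\frac1q\bfJ$, and let $\bfE_i$ be the sum of the $\bfP_L$ with $L\subseteq\calD_i\cup\set{0}$.
Then
\begin{equation*}
\bfB_i=p\bfE_i+d_i(p\bfE_0-\bfI).
\end{equation*}
The $n$ independent matrices $\bfI,\bfB_1,\dotsc,\bfB_m$ therefore have the same rational span as $\bfE_0,\dotsc,\bfE_m$.
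It follows that
\begin{equation*}
\calB_+=\Span_\bbQ\set{\bfI,\ \bfI_q\otimes\bfJ_{kh},\ \bfB_1\otimes\bfJ_{kh},\dotsc,\bfB_m\otimes\bfJ_{kh}}
\end{equation*}
is spanned by $n+1$ nonzero mutually orthogonal projections, namely the matrices $\bfE_i\otimes\frac1{kh}\bfJ$ for $i=0,\dotsc,m$ along with $\bfI_q\otimes(\bfI-\frac1{kh}\bfJ)$.
Thus $\calB_+$ is an algebra of symmetric matrices that is isomorphic to $\bbQ^{n+1}$.

Finally, let $\bfK=2\bfI_2-\bfJ_2$, and consider the $2m+3=2n+1$ matrices
\begin{gather*}
\bfA_0=\bfI_{vh}\otimes\bfI_2,
\qquad
\bfA'=\bfI_{vh}\otimes(\bfJ_2-\bfI_2),
\qquad
\bfA''=\bfI_q\otimes(\bfJ_{kh}-\bfI_{kh})\otimes\bfJ_2,\\
\bfA_i^\pm=\tfrac12\bigl(\bfB_i\otimes\bfJ_{kh}\otimes\bfJ_2\pm\widetilde{\bfS}_i\otimes\bfK\bigr),
\qquad i\in[m].
\end{gather*}
By our claim, these are nonzero and $\set{0,1}$-valued.
They sum to $\bfJ$ since $\sum_i\bfB_i=\bfJ-\bfI$.
Transposition fixes the first three, and it fixes or interchanges $\bfA_i^+$ and $\bfA_i^-$ according to the sign $\varepsilon_i$.
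Their rational span is
\begin{equation*}
(\calB_+\otimes\tfrac12\bfJ_2)\oplus(\calB_-\otimes\tfrac12\bfK).
\end{equation*}
Since $\frac12\bfJ_2$ and $\frac12\bfK$ are complementary orthogonal projections, this span is an algebra isomorphic to $\calB_+\oplus\calB_-$.
These matrices thus form an association scheme with the stated properties.
\end{proof}

\subsection{Splitting fields of commutative association schemes}

Applying Theorem~\ref{theorem.scheme} to fields shows that the conditions of Proposition~\ref{proposition.necessary} are sufficient.

\begin{corollary}
\label{corollary.fields}
A number field $\bbL\subseteq\bbC$ is the splitting field of a commutative association scheme if and only if it is Galois over $\bbQ$ and is totally real or CM.
It is the splitting field of a symmetric scheme if and only if it is Galois over $\bbQ$ and totally real.

Moreover, the Galois closure of any totally real field of degree $n\geq2$ is the splitting field of a symmetric scheme with $2n$ classes.
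\end{corollary}

\begin{proof}
Necessity is Proposition~\ref{proposition.necessary}.
For sufficiency, $\bbQ$ is the splitting field of $\set{\bfI,\bfJ-\bfI}$.
Now let $\calA$ be any totally real or CM field of degree $n\geq2$, with complex conjugation as its involution.
Theorem~\ref{theorem.scheme} gives a commutative scheme with $2n$ classes, which is symmetric when $\calA$ is totally real.
Its splitting field is generated by the images of the homomorphisms from $\bbQ^{n+1}\oplus\calA$ to $\bbC$, and so is the Galois closure of $\calA$.
\end{proof}

\begin{corollary}
\label{corollary.Norton}
There exists a symmetric association scheme with six classes whose splitting field has Galois group $S_3$.
In particular, the answer to Question~\ref{question.Norton} is no.
\end{corollary}

\begin{proof}
The polynomial $x^3-9x-6$ is irreducible by Eisenstein's criterion at $3$.
Its discriminant $1944=6\cdot18^2$ is positive and is not a square.
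Any root $\theta$ of it thus generates a totally real cubic field whose Galois closure has group $S_3$, and Corollary~\ref{corollary.fields} applies.
Every subfield of a cyclotomic field has abelian Galois group.
\end{proof}

To make this example more concrete, we can take $s_1=\theta$ and $s_2=\theta^2-\theta-6$.
The proof of Theorem~\ref{theorem.scheme} then gives symmetric ternary matrices with disjoint supports that satisfy
\begin{equation*}
\widetilde{\bfS}_1^2=6\alpha^2\bfI+\alpha(\widetilde{\bfS}_1+\widetilde{\bfS}_2),
\qquad
\widetilde{\bfS}_1\widetilde{\bfS}_2=\alpha(2\widetilde{\bfS}_1-\widetilde{\bfS}_2),
\qquad
\widetilde{\bfS}_2^2=12\alpha^2\bfI-2\alpha(\widetilde{\bfS}_1+\widetilde{\bfS}_2),
\end{equation*}
where $\alpha$ is their scale.
The noncyclotomic number $\alpha\theta$ is an eigenvalue of $\bfA_1^+$.

\section{Miscellanea}

We close with two more consequences of Theorem~\ref{theorem.scheme}.
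The first concerns schemes that need not be commutative.
When combined with Proposition~\ref{proposition.necessary}, the theorem immediately determines their simple components.

\begin{corollary}
A finite-dimensional simple $\bbQ$-algebra is isomorphic to a simple component of the adjacency algebra of an association scheme if and only if it admits a positive involution.
\end{corollary}

The division algebras that admit one were classified by Albert; see Section~21 of~\cite{Mumford70}.
They are far more varied than those that arise from groups.
By the theorem of Benard and Schacher~\cite{BenardS72}, the center of a simple component of a rational group algebra with Schur index $r$ contains a primitive $r$th root of unity.
This fails for schemes.
Indeed, $2$ splits in $\bbQ(\sqrt{-7})$, whose only roots of unity are $\pm1$.
For any $r\geq3$, consider the division algebra over this field with invariants $\frac1r$ and $-\frac1r$ at the two primes above $2$, and with invariant $0$ elsewhere.
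It has index $r$, and it admits a positive involution by Albert's classification.

\subsection{Krein parameters}

The \textit{Krein parameters} of a commutative scheme are, up to a rational factor, the structure constants of the entrywise product in the basis of primitive idempotents of its complex adjacency algebra.
Munemasa~\cite{Munemasa91} showed that every automorphism of the splitting field that fixes these parameters is central in its Galois group over $\bbQ$.
When that group has trivial center, the Krein parameters therefore generate the entire splitting field.
By Corollary~\ref{corollary.fields}, every totally real Galois number field whose group has trivial center is thus generated by the Krein parameters of a symmetric scheme.
In particular, the scheme of Corollary~\ref{corollary.Norton} has a noncyclotomic Krein parameter.

Together with~\cite{HermanM23}, Corollary~\ref{corollary.Norton} shows that the smallest number of classes in a counterexample to Question~\ref{question.Norton} is four, five or six.
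We do not know which of these it is.

\end{document}
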